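# Discrete series of affine Hecke algebras for arbitrary complex parameters

Claude

*Autonomous unpublished manuscript*

**Abstract.** Opdam and Solleveld classified the discrete series of affine Hecke algebras with positive parameters and found a product formula for their formal degrees. We extend both results to all nonzero complex parameters, roots of unity included, and to fields of any characteristic. We prove that the characters of the generic discrete series are Laurent polynomials in the parameters. We also classify the discrete series of graded Hecke algebras for all complex parameters, and prove the conjecture of Opdam and Solleveld on limits of discrete series.

## 1. Introduction

### 1.1. Notation

Let $(X,R_0,Y,R_0^\vee,F_0)$ be a semisimple based root datum of rank $n\ge1$, with Weyl group $W_0$, longest element $w_0$ and dominant cone $X^+$. Write $W=X\rtimes W_0=W^a\rtimes\Omega$, where $(W^a,S)$ is the affine Weyl group and $\Omega$ is the finite abelian group of elements of length zero.

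Take indeterminates $v_1,\dots,v_m$, one for each $W$-conjugacy class in $S$, and put
$$\Lambda=\mathbb Z[\zeta][v_1^{\pm1},\dots,v_m^{\pm1}],\qquad \zeta=e^{2\pi i/|W_0|}.$$
The generic affine Hecke algebra $H$ has a $\Lambda$-basis $(N_w)_{w\in W}$. The relations are $N_wN_{w'}=N_{ww'}$ when lengths add, and $(N_s-v_s)(N_s+v_s^{-1})=0$ for $s\in S$. For $q\in(\mathbb C^\times)^m$, let $H_q$ be the specialization at $q$, and put $|q|=(|q_1|,\dots,|q_m|)$.

For $\alpha\in R_0$, let $v_\alpha$ and $v'_\alpha$ be the parameters of the reflections in the hyperplanes $\alpha^\vee=0$ and $\alpha^\vee=1$. Put $a_\alpha=v_\alpha v'_\alpha$ and $b_\alpha=-v_\alpha/v'_\alpha$. For $t\in\operatorname{Hom}(X,\mathbb C^\times)$ define
$$i_q(t)=\#\{\alpha:\alpha(t)=a_\alpha(q)\}+\#\{\alpha:\alpha(t)=b_\alpha(q)\}-\#\{\alpha:\alpha(t)^2=1\}.$$
Call $t$ *residual for $q$* if $i_q(t)=n$. For positive $q$ this is the definition in [OS].

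For a face $f$ of the fundamental alcove $C$, let $S_f\subset S$ be the set of reflections fixing $f$. Let $W_f=\langle S_f\rangle$, and let $\Omega_f$ be the stabilizer of $f$ in $\Omega$. The $N_u$ with $u\in G_f:=W_f\rtimes\Omega_f$ span a subalgebra $H(f)$ of finite rank. Call $q$ *nonresonant* if every $H_q(f)$ is semisimple. The nonresonant parameters form a Zariski open set containing all positive ones.

### 1.2. Known results

Opdam and Solleveld [OS] proved the following for positive parameters.

**(OS1)** The irreducible discrete series for all positive $q$ form an étale space over $\mathbb R_{>0}^m$. Its local sections are the families with continuous characters. It has finitely many connected components $\delta$, the *generic discrete series*. Each is a section $q\mapsto\delta(q)$ over an explicit open set $U_\delta$ [OS, 3.9, 5.7–5.10].

**(OS2)** The central character of $\delta(q)$ is $W_0r_\delta(q)$, and it is residual for $q\in U_\delta$. Each $x(r_\delta)$, $x\in X$, is a root of unity times a Laurent monomial in the $v_i$ [OS, 2.58, 5.3].

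**(OS3)** The formal degree of $\delta(q)$ is the value at $q$ of
$$\operatorname{fd}_\delta=\mathrm{const}\cdot\prod_{\alpha>0}v_\alpha^{-2}\cdot\frac{\prod'_{\alpha\in R_0}\bigl(1-\alpha(r_\delta)^2\bigr)}{\prod'_{\alpha\in R_0}\bigl(1-a_\alpha^{-1}\alpha(r_\delta)\bigr)\ \prod'_{\alpha\in R_0}\bigl(1-b_\alpha^{-1}\alpha(r_\delta)\bigr)}.\tag{1.1}$$
The primes omit the factors that vanish identically [OS, 5.12].

They also listed the generic discrete series outside type $E$ [OS, 7.1, 8.7]. Ciubotaru, M. Kato and S. Kato [CKK] found the constants for classical types. The best general result is due to Ciubotaru and Opdam [CO]. They parametrize the discrete series uniformly in all types, compute all the constants, and continue each family algebraically along curves of parameters. Their classification is again for positive parameters.

For other parameters, the classifications I know concern special cases:

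- equal parameters that are not roots of unity [KL];
- parameters of geometric origin [L3];
- type $C$ under restrictions on the parameters [Ka2, CK];
- rank two [En, An].

Chan [Ch] proved Ext-vanishing and an upper bound for the number of discrete series of graded Hecke algebras with complex parameters. The papers [CH, He] treat the cocenter and the rigid quotient of the Grothendieck group for general parameters, but do not classify discrete series.

### 1.3. New results

**Theorem A.** *For every generic discrete series $\delta$ there is a $\Lambda$-linear map $\chi_\delta:H\to\Lambda$ whose value at each $q\in U_\delta$ is the character of $\delta(q)$. Its value at any $q\in(\mathbb C^\times)^m$ is the character of an $H_q$-module $\delta_q$.*

For every complex $q$, the algebra $H_q$ acts on $\ell^2(W)$ by left multiplication. Call a simple module *square-integrable* if it embeds in $\ell^2(W)$. Call it a *discrete series* if it is isomorphic to a direct summand of $\ell^2(W)$.

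These notions agree for positive $q$. In general, the discrete series are exactly the square-integrable simple modules $L$ that have a formal degree (Proposition 3.5). This means that there is a number $\operatorname{fd}(L)\in\mathbb C^\times$ with
$$\sum_{w\in W}\lambda(N_w\xi)\,\lambda'(N_{w^{-1}}\xi')=\operatorname{fd}(L)^{-1}\lambda(\xi')\lambda'(\xi)\qquad(\xi,\xi'\in L,\ \lambda,\lambda'\in L^*).$$

**Theorem B.** *Let $q\in(\mathbb C^\times)^m$ be arbitrary.*

1. *The map $\delta\mapsto\delta_q$ is a bijection from*
$$\{\delta:\ |q|\in U_\delta\ \text{ and }\ r_\delta(q)\text{ is residual for }q\}$$
*onto the set of isomorphism classes of discrete series of $H_q$. The module $\delta_q$ has central character $W_0r_\delta(q)$ and formal degree $\operatorname{fd}_\delta(q)$.*
2. *If $|q|\in U_\delta$, then $i_q(r_\delta(q))\ge n$. Equality holds exactly when $\operatorname{fd}_\delta$ is regular at $q$.*
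3. *If $q$ is nonresonant, equality always holds, and every square-integrable simple module is a discrete series. Thus the square-integrable simple modules of $H_q$ and of $H_{|q|}$ are in canonical dimension-preserving bijection.*

Now consider other fields. A *datum* $(K,q,\nu)$ consists of an algebraically closed field $K$, a ring homomorphism $q:\Lambda\to K$, and a group homomorphism $\nu:K^\times\to\mathbb R$. Put $H_q=H\otimes_\Lambda K$ and $\nu(q)=(\nu(q(v_i)))_i\in\mathbb R^m$.

A finite-dimensional $H_q$-module is *square-integrable* if all its weights $t$ (see §2) satisfy Casselman's condition
$$\nu(x(t))<0\qquad\text{for all }x\in X^+\setminus\{0\}.$$
It is a *discrete series* if it is also simple and of finite projective dimension. By Proposition 3.5, these definitions agree with the previous ones when $K=\mathbb C$ and $\nu=\log|\cdot|$.

**Theorem C.** *Let $(K,q,\nu)$ be any datum. If $\nu(q)\in\log U_\delta$, then $\operatorname{fd}_\delta^{-1}$ lies in the local ring $\Lambda_{\ker q}$. The discrete series of $H_q$ correspond bijectively to the $\delta$ with*
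$$\nu(q)\in\log U_\delta\quad\text{and}\quad q(\operatorname{fd}_\delta^{-1})\neq0,$$
*and have characters $q\circ\chi_\delta$. If $q$ is nonresonant, the second condition is automatic and every square-integrable simple module is a discrete series.*

Finally, let $\mathbf H_k=\operatorname{Sym}(X_{\mathbb C})\otimes\mathbb C[W_0]$ be the graded Hecke algebra, with relations $xs_\alpha-s_\alpha\, s_\alpha(x)=k_\alpha\langle x,\alpha^\vee\rangle$ for $\alpha\in F_0$. Its discrete series are the simple modules whose weights have negative real part on $X^+\setminus\{0\}$. The next theorem extends [OS, Theorem 7.1] from real to complex $k$.

**Theorem D.** *There are finitely many families $k\mapsto\delta_k$ of $\mathbf H_k$-modules, defined for all complex $k$, and open convex polyhedral cones $V_\delta$, with the following properties.*

1. *The character of $\delta_k$ is polynomial in $k$, and its weights are linear in $k$.*
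2. *For every complex $k$, the $\delta_k$ with $\operatorname{Re}k\in V_\delta$ are the discrete series of $\mathbf H_k$, each occurring once. In particular, the discrete series of $\mathbf H_k$ and $\mathbf H_{\operatorname{Re}k}$ are in canonical bijection.*
3. *Any family of discrete series with continuous character, over a connected set of parameters, is a restriction of one of these families.*

Parts 1 and 3 give the limits conjectured in [OS, Conjecture 7.5]. Theorem A shows that the limits along curves constructed in [CO] do not depend on the curve, as was expected in [CO, §1].

**Scope.** We use (OS1)–(OS3) as input. At resonant parameters an affine Hecke algebra can also have square-integrable simple modules with no formal degree. We prove that there are finitely many, but we do not classify them. Example 8.2 shows that they need not even be constituents of the $\delta_q$ with $|q|\in U_\delta$.

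The deformation argument of [OS] uses $C^*$-algebras and therefore positivity. Ours is modelled on the theory of characters of defect zero [GP, Chapter 7].

## 2. Weights

In §§2–4 we fix a datum and use the algebraic definitions.

We recall the Bernstein presentation, which is valid over $\Lambda$ ([L2], [Vi], [OS, 2.3]). There is a commutative subalgebra $\mathcal A=\bigoplus_{x\in X}\Lambda\theta_x\cong\Lambda[X]$ with $\theta_x=N_x$ for $x\in X^+$. The $N_w$, $w\in W_0$, form a basis of $H$ over $\mathcal A$ on either side. The subalgebra $\mathcal A^{W_0}$ is central, and $H$ is finite over it. So simple $H_q$-modules are finite-dimensional. The *weights* of a module are the $t\in\operatorname{Hom}(X,K^\times)$ for which it has an $\mathcal A$-eigenvector.

For $\alpha\in F_0$ and $s=s_\alpha$,
$$\theta_xN_s-N_s\theta_{sx}=g_\alpha(\theta_x-\theta_{sx}),\qquad g_\alpha=\frac{(v_\alpha-v_\alpha^{-1})+(v'_\alpha-v_\alpha'^{-1})\theta_{-\alpha}}{1-\theta_{-2\alpha}}.\tag{2.1}$$
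Put $\iota_\alpha=N_s-g_\alpha$ and $y=\theta_{-\alpha}$. Then
$$\theta_x\iota_\alpha=\iota_\alpha\theta_{sx},\qquad \iota_\alpha^2=\frac{(y-a_\alpha)(y-a_\alpha^{-1})(y-b_\alpha)(y-b_\alpha^{-1})}{(1-y^2)^2}.\tag{2.2}$$

Call $\alpha\in R_0$ *critical at $t$* if $\alpha(t)\in\{\pm1,q(a_\alpha)^{\pm1},q(b_\alpha)^{\pm1}\}$. Put
$$\mathcal P(t)=\{p\in X_{\mathbb R}:\langle p,\alpha^\vee\rangle\ge0\text{ for all positive }\alpha\text{ critical at }t\}.$$

**Lemma 2.1.** *Let $t$ be a weight of a square-integrable module. The linear form extending $x\mapsto\nu(x(t))$ is negative on $\mathcal P(t)\setminus\{0\}$. Every $x(t)$ has a positive power that is a Laurent monomial in the $q(v_i)$. For fixed $(K,q)$, only finitely many simple modules are square-integrable for some $\nu$.*

*Proof.* If a simple root $\alpha$ is not critical at a weight $t'$, then $s_\alpha t'$ is also a weight, by (2.2).

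Let $\mathcal C$ be the closed dominant chamber. The cone $\mathcal P(t)$ is a union of chambers $w^{-1}\mathcal C$. A minimal gallery from $\mathcal C$ to such a chamber crosses no critical wall. Hence $wt$ is a weight, and Casselman's condition for $wt$ says that the form is negative on $w^{-1}\mathcal C\setminus\{0\}$.

It follows that $\mathcal P(t)$ contains no line. So the critical roots span a sublattice of finite index in $X$. This gives the second assertion and leaves finitely many possibilities for $t$. A simple module with weight $t$ is a quotient of the finite-dimensional module $H_q\otimes_{\mathcal A}t$. ∎

## 3. The averaging operator

We give an algebraic meaning to $\sum_{w\in W}N_w\phi N_{w^{-1}}$. The rationality of series of this kind goes back to Gyoja [Gy], and Reeder [Re] used such sums to compute formal degrees.

Choose positive multiples $x_1,\dots,x_n\in\mathbb ZR_0$ of the fundamental weights. For $\mathbf j\in\mathbb N^n$ put $x(\mathbf j)=\sum j_ix_i$. Let $B$ be the finite set of $y\in W$ such that $yC$ lies in the box $\Pi=\sum_i(0,1)x_i$.

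Put ${}^fW=\{w:\ell(sw)>\ell(w)\text{ for all }s\in S_f\}$. Choose a transversal $\Omega^f$ for $\Omega/\Omega_f$ and put $D_f={}^fW\cap\Omega^fW^a$. Multiplication $G_f\times D_f\to W$ is a length-additive bijection. Let $\mathcal F$ be a set of representatives for the $\Omega$-orbits of faces of $C$.

**Lemma 3.1.**

1. *The map $(u,\mathbf j,y)\mapsto u\,x(\mathbf j)\,y$ is a length-additive bijection $W_0\times\mathbb N^n\times B\to W$.*
2. *Whether $u\,x(\mathbf j)\,y\in D_f$ depends only on $u$, $y$ and the support of $\mathbf j$.*
3. *For $w\in W^a$, the faces $f$ with $w\in{}^fW$ span a quotient of the cellular chain complex of $\overline C$. This quotient is the whole complex if $w=e$, and is exact otherwise.*

*Proof.* (1) Write $w=uw'$ with $u\in W_0$ and $w'C$ dominant. Then $w'$ is minimal in $W_0w'$. The alcove $w'C$ lies in a unique translate $x(\mathbf j)+\Pi$. Lengths add because
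$$\ell(w')=\sum_{\alpha>0}\lfloor\langle p,\alpha^\vee\rangle\rfloor\qquad(p\in w'C).$$

(2) The image of $w=u\,x(\mathbf j)\,y$ in $\Omega$ is that of $y$. Let $s\in S$ have affine root $\beta^\vee+\epsilon$, with $\epsilon\in\{0,1\}$. Then $\ell(sw)>\ell(w)$ means
$$\langle x(\mathbf j)+p,u^{-1}\beta^\vee\rangle+\epsilon>0\qquad(p\in yC).$$
This always holds if $u^{-1}\beta>0$. If $u^{-1}\beta<0$, it fails unless $\langle x(\mathbf j),u^{-1}\beta^\vee\rangle=0$, and then it does not involve $\mathbf j$. The vanishing of this pairing depends only on the support of $\mathbf j$.

(3) The complex is a tensor product over the irreducible components, so assume $R_0$ is irreducible. For $w\ne e$, the set $\{s:\ell(sw)>\ell(w)\}$ is a proper subset of $S$. It is nonempty because $W^a$ is infinite. The quotient is the Koszul complex on its subsets, which is exact. ∎

Let $O$ be a commutative $\Lambda$-algebra, and let $M,M'$ be $H_O$-modules that are free of finite rank over $O$. The operators $E_i(\phi)=N_{x_i}\phi N_{-x_i}$ on $\operatorname{Hom}_O(M,M')$ commute. For $D=W$ or $D=D_f$, put
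$$I_D(\phi;z)=\sum_{w\in D}z^{\ell(w)}N_w\phi N_{w^{-1}},\qquad \Delta(z)=\prod_i\det\bigl(1-z^{\ell(x_i)}E_i\bigr).$$
By Lemma 3.1, the power series $I_D(\phi;z)$ is a finite sum of terms
$$z^{\ell(u)+\ell(y)}\,N_u\Bigl[\prod_{i\in J}\frac{z^{\ell(x_i)}E_i}{1-z^{\ell(x_i)}E_i}\,(N_y\phi N_{y^{-1}})\Bigr]N_{u^{-1}},\qquad J\subset\{1,\dots,n\}.$$
So $\Delta(z)I_D(\phi;z)$ is a polynomial in $z$. If $\Delta(1)\in O^\times$, define $I_D(\phi)$ to be its value at $z=1$ divided by $\Delta(1)$. Write $I=I_W$. **This construction commutes with every base change.**

The operator $I$ is defined for any two square-integrable $H_q$-modules. Indeed, for $x\in X^+$ put $x^*=-w_0(x)\in X^+$. Both sides of $w_0\cdot x^*=(-x)\cdot w_0$ are length-additive, so $N_{-x}=N_{w_0}\theta_{x^*}N_{w_0}^{-1}$. Thus $\nu$ is negative on every eigenvalue of $E_i$, and $\Delta(1)\ne0$.

The algebra $H(f)$ is symmetric, with dual bases $(N_u)$ and $(N_{u^{-1}})$. Therefore
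$$\operatorname{Tr}_f(\psi)=\sum_{u\in G_f}N_u\psi N_{u^{-1}}$$
is $H(f)$-linear. By the Gaschütz–Ikeda criterion, a finite-dimensional $H_q(f)$-module is projective if and only if its identity map has the form $\operatorname{Tr}_f(\psi)$ [GP, §7.1].

**Lemma 3.2.** *Whenever $I$ is defined, $I(\phi)$ is $H$-linear and*
$$I(\phi)=\operatorname{Tr}_f(I_{D_f}(\phi)).\tag{3.1}$$
*If $M=M'$, then also*
$$\operatorname{tr}(I(\phi)\psi)=\operatorname{tr}(\phi I(\psi)),\tag{3.2}$$
$$\sum_{f\in\mathcal F}(-1)^{\dim f}\operatorname{tr}I_{D_f}(\phi)=\operatorname{tr}\phi.\tag{3.3}$$

*Proof.* Each formula comes from an identity of power series, by multiplying by $\Delta(z)$ and setting $z=1$. For (3.1) use $W=G_fD_f$. Since the $H(f)$ generate $H$, (3.1) shows that $I(\phi)$ is $H$-linear. For (3.2) replace $w$ by $w^{-1}$.

For (3.3), note that $\operatorname{tr}(N_w\phi N_{w^{-1}})$ is unchanged by $w\mapsto\omega w$ for $\omega\in\Omega$. Also, $\omega w\in{}^fW$ if and only if $w\in{}^{\omega^{-1}f}W$. Hence
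$$\sum_{f\in\mathcal F}(-1)^{\dim f}\operatorname{tr}I_{D_f}(\phi;z)=\sum_{w\in W^a}z^{\ell(w)}\operatorname{tr}(N_w\phi N_{w^{-1}})\sum_{f:\,w\in{}^fW}(-1)^{\dim f}.$$
The inner sum runs over all faces. By Lemma 3.1(3) it is $1$ for $w=e$ and $0$ otherwise. ∎

The next resolution is that of [OS1]. We include a proof valid for every datum. Let $\epsilon_f$ be the orientation character of $\Omega_f$ on $f$.

**Lemma 3.3.** *Every $H_q$-module $M$ has a resolution $0\to C_n\to\dots\to C_0\to M\to0$ with*
$$C_j=\bigoplus_{f\in\mathcal F,\ \dim f=j}H_q\otimes_{H_q(f)}(M\otimes\epsilon_f).$$

*Proof.* Let $H^a$ and $H^a(f)$ be the Hecke algebras of $W^a$ and $W_f$ over $K$. Then $C_j=\bigoplus H^a\otimes_{H^a(f)}M$, summed over all faces of dimension $j$. Here $\omega\in\Omega$ maps the summand for $f$ to that for $\omega f$ by
$$h\otimes\xi\mapsto\pm N_\omega hN_\omega^{-1}\otimes N_\omega\xi,$$
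with the sign given by orientations. The differentials are the natural projections, multiplied by incidence numbers.

The summand for $f$ is $\bigoplus N_w\otimes M$, over the $w\in W^a$ with $w^{-1}\in{}^fW$. Filter by $\ell(w)$. The associated graded complex is the direct sum, over $w$, of $M$ tensored with the complex of Lemma 3.1(3) for $w^{-1}$. Its homology is $M$ in degree $0$, coming from $w=e$. ∎

If $M$ is simple and square-integrable, then $I(\phi)$ is a scalar by Schur's lemma. Taking $\operatorname{tr}\psi=1$ in (3.2) gives a constant $c_M\in K$ with
$$I(\phi)=c_M\operatorname{tr}(\phi)\operatorname{id}_M\qquad\text{for all }\phi.\tag{3.4}$$

**Proposition 3.4.** *Let $M\neq0$ be a square-integrable module satisfying (3.4). The following are equivalent, and they imply that $M$ is simple and has projective dimension at most $n$.*

- (a) *$c_M\ne0$.*
- (b) *$M$ is projective over every $H_q(f)$.*
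- (c) *$M$ has finite projective dimension.*

*Proof.* Assume (a). Then $\operatorname{id}_M=I(\phi)$ for some $\phi$, and (3.1) gives (b). Given a nonzero submodule, we can choose this $\phi$ with image inside it. Then $I(\phi)$ has image inside it too, so $M$ is simple.

Assume (b), and write $\operatorname{id}_M=\operatorname{Tr}_f(\psi_f)$. Then
$$\operatorname{tr}I_{D_f}(\phi)=\operatorname{tr}\bigl(I_{D_f}(\phi)\operatorname{Tr}_f(\psi_f)\bigr)=\operatorname{tr}\bigl(\operatorname{Tr}_f(I_{D_f}(\phi))\,\psi_f\bigr)=c_M\operatorname{tr}\phi\operatorname{tr}\psi_f.$$
Now (3.3) gives
$$c_M\sum_{f\in\mathcal F}(-1)^{\dim f}\operatorname{tr}\psi_f=1,$$
which proves (a). Under (b), Lemma 3.3 is a projective resolution of length $n$, which proves (c).

Finally, (c) implies (b) because $H_q$ is free over the self-injective algebra $H_q(f)$. ∎

**Proposition 3.5.** *Let $K=\mathbb C$ and $\nu=\log|\cdot|$, and let $L$ be simple. Then $L$ embeds in $\ell^2(W)$ if and only if it satisfies Casselman's condition. In that case it is a direct summand if and only if $c_L\ne0$, and then $\operatorname{fd}(L)=c_L^{-1}$.*

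*Proof.* View $\ell^2(W)$ as a space of formal sums $\sum h_wN_w$, on which $H_q$ acts boundedly on both sides. The $H_q$-linear maps from $L$ to the space of all formal sums are
$$j_\lambda(\xi)=\sum_w\lambda(N_{w^{-1}}\xi)N_w\qquad(\lambda\in L^*).$$
They satisfy $j_\lambda(\xi)h=j_{\lambda\circ h}(\xi)$. So if $L$ embeds, then every $j_\lambda$ takes values in $\ell^2(W)$. Evaluating on an eigenvector of weight $t$ shows that $(x(t)^j)_{j\ge0}$ is square-summable for $x\in X^+\setminus\{0\}$. This is Casselman's condition.

Conversely, that condition and Lemma 3.1(1) give $\sum_w\|N_w\|_L<\infty$. So $L$ embeds, and $I(\phi)$ is the sum of the convergent series $\sum_wN_w\phi N_{w^{-1}}$. For $\phi$ of rank one, (3.4) is then the orthogonality relation of §1.3, with $c_L$ in place of $\operatorname{fd}(L)^{-1}$.

The space $\ell^2(W)=H_q(f)\otimes\ell^2(D_f)$ is free over $H_q(f)$. So a direct summand satisfies Proposition 3.4(b). Conversely, for $\xi_0\in L$ the map $p(\sum h_wN_w)=\sum h_wN_w\xi_0$ is bounded and $H_q$-linear, and $p\circ j_\lambda=c_L\lambda(\xi_0)\operatorname{id}$. So $L$ splits off when $c_L\ne0$. ∎

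For positive $q$, the number $c_L^{-1}$ is the Plancherel mass of $L$, by [OS, 2.15].

## 4. Vanishing of extensions

We use the complex of S.-I. Kato [Ka1]. The strategy follows Chan's proof for graded algebras [Ch].

**Proposition 4.1.** *Let $M$ and $M'$ be square-integrable, with $M$ of projective dimension at most $n$. Then $\operatorname{Ext}^j_{H_q}(M,M')=0$ for all $j>0$.*

*Proof.* For $P\subset F_0$, let $H^P\subset H_q$ be generated by the $\theta_x$ and the $N_{s_\alpha}$ with $\alpha\in P$. Let $W^P$ be the set of minimal representatives of $W_0/W_P$. Put
$$V_P=H_q\otimes_{H^P}M'=\bigoplus_{w\in W^P}N_w\otimes M'.$$

*Step 1: $\operatorname{Ext}^*_{H_q}(M,V_P)=0$ for $P\ne F_0$.* Let $d$ be the longest element of $W^P$, and put $P'=-w_0P$. Then $dW_P=W_{P'}d=W_{P'}w_0$. By this and (2.1), the subspace $V'=\bigoplus_{w\ne d}N_w\otimes M'$ is stable under $H^{P'}$. The weights of $V_P/V'$ are the $dt'$, where $t'$ is a weight of $M'$.

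Consider the adjoint map
$$V_P\to\operatorname{Hom}_{H^{P'}}(H_q,V_P/V').$$
Take a nonzero element $\sum N_w\otimes\xi_w$ of $V_P$, and let $w_1$ be of maximal length with $\xi_{w_1}\ne0$. Since $\ell(dw_1^{-1})=\ell(d)-\ell(w_1)$, multiplying by $N_{dw_1^{-1}}$ gives $N_d\otimes\xi_{w_1}$ modulo $V'$. So the adjoint map is injective, and it is bijective by dimension. Therefore
$$\operatorname{Ext}^*_{H_q}(M,V_P)=\operatorname{Ext}^*_{H^{P'}}(M,V_P/V').$$

Choose $x\in X^+\setminus\{0\}$ fixed by $W_{P'}$. Then $\theta_x$ is central in $H^{P'}$. Its eigenvalues on $M$ have $\nu<0$. Its eigenvalues on $V_P/V'$ are $(d^{-1}x)(t')=(w_0x)(t')$, and these have $\nu>0$. So the Ext groups vanish.

*Step 2.* The natural projections, with Koszul signs, make $\mathcal K_j=\bigoplus_{|P|=n-j}V_P$ into a complex. Filter it by $\ell(w)$. The graded piece for $w$ is $M'$ tensored with the Koszul complex on the subsets of $\{\alpha\in F_0:w\alpha>0\}$. This is exact unless $w=w_0$, in which case it lies in degree $n$. So there is an exact sequence
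$$0\to Z\to\mathcal K_n\to\dots\to\mathcal K_1\to M'\to0.$$
By Step 1, $\operatorname{Ext}^j(M,M')\cong\operatorname{Ext}^{j+n}(M,Z)$. This is zero for $j>0$. ∎

Combining this with Lemma 3.3 gives, for a discrete series $M$ and any square-integrable $M'$,
$$\dim\operatorname{Hom}_{H_q}(M,M')=\sum_{f\in\mathcal F}(-1)^{\dim f}\dim\operatorname{Hom}_{H_q(f)}(M\otimes\epsilon_f,M').\tag{4.1}$$

## 5. Generic modules and specialization

Let $F$ be the fraction field of $\Lambda$, and $\overline F$ an algebraic closure.

**Lemma 5.1.** *Each $H_F(f)$ is split semisimple.*

*Proof.* The generic Hecke algebra of a finite Weyl group is isomorphic to its group algebra over the field generated by the $v_s$ [GP, 8.1.7, 9.3.5]. For simply laced groups, Lusztig's isomorphism [L1] is canonical, so it commutes with diagram automorphisms.

The group $\Omega_f$ preserves root lengths. Hence the stabilizer of a non-simply-laced component of $W_f$ acts trivially on that component. Choose an isomorphism as above for one component in each $\Omega_f$-orbit, and transport it to the others. The tensor product of these isomorphisms is $\Omega_f$-equivariant, so $H_F(f)\cong F[G_f]$.

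The finite group $G_f$ embeds in $W_0$. By Brauer's theorem it is split over $\mathbb Q(\zeta)$. ∎

Let $\mathcal D$ be the set of isomorphism classes of simple $H_{\overline F}$-modules that are square-integrable for some $\nu:\overline F^\times\to\mathbb R$. In §6 we identify $\mathcal D$ with the set of generic discrete series.

By Lemma 2.1, $\mathcal D$ is finite. Moreover, for each weight $t$ of $\delta\in\mathcal D$ and each $i$, a positive power of $x_i(t)$ is a monomial $v^{\mathbf e}$. Let $V_\delta\subset\mathbb R^m$ be the nonempty open convex cone defined by the finitely many inequalities $\mathbf e\cdot k<0$. Then $\delta$ is square-integrable for $\nu$ exactly when $(\nu(v_i))_i\in V_\delta$.

By Lemma 5.1 and Proposition 3.4, each $\delta\in\mathcal D$ is a discrete series for such $\nu$. Write $\chi_\delta$ for its character, $c_\delta$ for the constant in (3.4), and $\Delta_\delta$ for $\Delta(1)$ computed on $\operatorname{End}(\delta)$.

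**Proposition 5.2.** *For $\delta\in\mathcal D$, the elements $\chi_\delta(N_w)$, $\Delta_\delta$ and $\Delta_\delta c_\delta$ lie in $\Lambda$.*

*Proof.* Let $\sigma\in\operatorname{Gal}(\overline F/F)$. The weights of $\delta^\sigma$ differ from those of $\delta$ by roots of unity, so the two modules are square-integrable for the same $\nu$. By Lemma 5.1 they have isomorphic restrictions to every $H_{\overline F}(f)$. So (4.1) gives
$$\dim\operatorname{Hom}(\delta,\delta^\sigma)=\dim\operatorname{Hom}(\delta,\delta)=1.$$
Thus $\delta^\sigma\cong\delta$, and all the elements in question lie in $F$.

Let $O\supset\Lambda$ be a valuation ring of $\overline F$. The weights of $\delta$ take values in $O^\times$, so $\mathcal A^{W_0}$ acts by scalars in $O$. The $H_O$-module $\delta_O$ generated by a basis of $\delta$ is therefore finitely generated over $O$. Being torsion-free, it is free.

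Computing in $\delta_O$ shows that all the elements lie in $O$. As $O$ is arbitrary, they are integral over $\Lambda$, and $\Lambda$ is integrally closed. ∎

Now let $(K,q,\nu)$ be any datum. Extend $q$ to a homomorphism $\rho:O\to K$, where $O$ is a valuation ring of $\overline F$ with maximal ideal $\ker\rho$ [AM, 5.19–5.21]. Put
$$\delta_q=\delta_O\otimes_\rho K.$$
Its character is $q\circ\chi_\delta$. Intersecting an $\mathcal A$-stable flag with $\delta_O$ shows that its weights are the reductions of the weights of $\delta$. So $\delta_q$ is square-integrable exactly when $\nu(q)\in V_\delta$.

In that case $q(\Delta_\delta)\ne0$, so $c_\delta\in\Lambda_{\ker q}$. By base change, $\delta_q$ satisfies (3.4) with the constant $q(c_\delta)$.

**Theorem 5.3.** *The map $\delta\mapsto\delta_q$ is a bijection from*
$$\{\delta\in\mathcal D:\ \nu(q)\in V_\delta,\ q(c_\delta)\ne0\}$$
*onto the isomorphism classes of discrete series of $H_q$. If $q$ is nonresonant, the second condition is automatic and every square-integrable simple module is a discrete series.*

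*Proof.* Proposition 3.4 shows that these $\delta_q$ are discrete series. It also gives the last sentence.

*Injectivity.* Let $\delta\ne\delta'$ lie in the set. By Schur's lemma, $I$ vanishes on $\operatorname{Hom}_O(\delta_O,\delta'_O)$. Hence it vanishes on $\operatorname{Hom}_K(\delta_q,\delta'_q)$. It does not vanish on $\operatorname{End}_K(\delta_q)$, so $\delta_q\not\cong\delta'_q$.

*Surjectivity.* Let $L$ be a discrete series. We lift $L$ to generic parameters and then identify the lift.

In characteristic zero put $A=K$. In positive characteristic, let $A$ be the ring of Witt vectors of $K$ with the $|W_0|$-th roots of unity adjoined. In both cases $q|_{\mathbb Z[\zeta]}$ lifts to an embedding of $\mathbb Z[\zeta]$ in $A$. Choose lifts $\tilde q_i\in A$ of $q(v_i)$. Then $v_i\mapsto\tilde q_i+u_i$ embeds $\Lambda$ in the complete local domain $\widehat O=A[[u_1,\dots,u_m]]$. Let $\mathfrak m$ be its maximal ideal.

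The algebra $H_{\widehat O}$ is free over $\widehat O$. So the obstruction to extending a lift of $L$ from $\widehat O/\mathfrak m^j$ to $\widehat O/\mathfrak m^{j+1}$ lies in
$$HH^2(H_q,\operatorname{End}_KL)\otimes\mathfrak m^j/\mathfrak m^{j+1}=\operatorname{Ext}^2_{H_q}(L,L)\otimes\mathfrak m^j/\mathfrak m^{j+1}.$$
This is zero by Proposition 4.1. Hence $L$ lifts to an $H_{\widehat O}$-module $\widetilde L$ that is free over $\widehat O$. By Burnside's theorem and Nakayama's lemma, $H_{\widehat O}$ surjects onto $\operatorname{End}_{\widehat O}\widetilde L$. So $\widetilde L_{\mathbb E}$ is simple over an algebraic closure $\mathbb E\supset\overline F$ of the fraction field of $\widehat O$.

Extend the residue map of $\widehat O$ to $\rho':O'\to K$, where $O'$ is a valuation ring of $\mathbb E$. The weights of $\widetilde L_{\mathbb E}$ take values in $O'^\times$ and reduce to the weights of $L$. Since $\mathbb R$ is divisible, $\nu\circ\rho'$ extends from $O'^\times$ to a homomorphism $\tilde\nu:\mathbb E^\times\to\mathbb R$. Then $\widetilde L_{\mathbb E}$ is square-integrable for $\tilde\nu$, and $\tilde\nu(v_i)=\nu(q(v_i))$.

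By Lemma 2.1, a weight $t$ of $\widetilde L_{\mathbb E}$ takes values in $\overline F$. So $\widetilde L_{\mathbb E}\cong\delta\otimes_{\overline F}\mathbb E$ for some composition factor $\delta$ of $H_{\overline F}\otimes_{\mathcal A}t$. Thus $\delta\in\mathcal D$ and $\nu(q)\in V_\delta$.

Reducing $\widetilde L$ modulo $\mathfrak m$ gives $q\circ\chi_\delta=\chi_L$ and $q(c_\delta)=c_L\ne0$. So $\delta_q$ and $L$ are simple modules with the same character, and are therefore isomorphic. ∎

## 6. Proofs of Theorems A, B and C

Take $K=\mathbb C$ and $\nu=\log|\cdot|$. Positive parameters are nonresonant, and for them Casselman's condition characterizes the discrete series of [OS] (see [OS, 2.25]).

By Proposition 5.2 and Theorem 5.3, each $\delta\in\mathcal D$ gives a section $q\mapsto\delta_q$ of the étale space in (OS1), over the connected open set $\exp V_\delta$. The images of these sections are open, are disjoint, and cover the space. So they are its connected components.

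This identifies $\mathcal D$ with the set of generic discrete series, and shows that $U_\delta=\exp V_\delta$. By Proposition 3.5, $c_\delta=\operatorname{fd}_\delta^{-1}$ on $U_\delta$, and hence as rational functions. Theorem A now follows from Proposition 5.2, and Theorem C from Theorem 5.3.

We turn to Theorem B. An element $z\in\mathbb Z[X]^{W_0}$ acts on $\delta$ by the Laurent polynomial $\chi_\delta(z)/\dim\delta$. This agrees with $z(r_\delta)$ on $U_\delta$, and hence everywhere. So $\delta_q$ has central character $W_0r_\delta(q)$.

The number $i_q(r_\delta(q))$ counts the factors in the denominator of (1.1) that vanish at $q$, minus those in the numerator, with the omitted factors included. Evaluating at a generic point of $U_\delta$ shows that the omitted factors contribute $n$. Every other factor is a nonzero function $1-\eta v^{\mathbf e}$, with $\eta$ a root of unity. Such a function vanishes to order at most one at any point. Therefore
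$$\operatorname{ord}_q(c_\delta)=i_q(r_\delta(q))-n,$$
where $\operatorname{ord}_q$ is the valuation given by the order of vanishing at $q$.

If $|q|\in U_\delta$, then $c_\delta$ is regular at $q$. So this order is nonnegative, and it is zero exactly when $c_\delta(q)\ne0$. This proves part 2. Parts 1 and 3 follow from Theorem 5.3 and Proposition 3.5. ∎

## 7. Proof of Theorem D

Replace $\Lambda$ by the polynomial ring $\mathbb Q[k]$. Take $K$ of characteristic zero and $\nu:K\to\mathbb R$ additive. For $K=\mathbb C$ we use $\nu=\operatorname{Re}$.

*Weights.* Now $\iota_\alpha=s_\alpha-k_\alpha/\alpha$ and $\iota_\alpha^2=1-k_\alpha^2/\alpha^2$. The proof of Lemma 2.1 applies with critical values $0,\pm k_\alpha$. So the set $\mathcal D$ of simple square-integrable modules over $\overline F$ is finite, and their weights are rational linear forms in $k$. These forms define the cones $V_\delta$.

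*Extensions.* For all complex parameters, every module $M$ has a Koszul-type projective resolution with terms $\mathbf H_k\otimes_{\mathbb C[W_0]}(M\otimes\wedge^jX)$, $0\le j\le n$ [Ch, Theorem 3.4]. Embedding $\overline F$ in $\mathbb C$ shows that the same complex is exact over $\overline F$.

The proof of Proposition 4.1 applies with $w$ and $x$ in place of $N_w$ and $\theta_x$. So higher Ext groups between square-integrable modules vanish, and
$$\dim\operatorname{Hom}(M,M')=\sum_j(-1)^j\dim\operatorname{Hom}_{W_0}(M\otimes\wedge^jX,M').\tag{7.1}$$
In particular, square-integrable modules are semisimple, and a simple one is determined by its restriction to $W_0$.

*Specialization.* Since $\mathbb Q[W_0]$ is split, the proof of Proposition 5.2 shows that $\chi_\delta$ takes values in $\mathbb Q[k]$. This proves part 1. The specialization $\delta_k$ has the same $W_0$-character as $\delta$, and it is square-integrable exactly when $\operatorname{Re}k\in V_\delta$. For $\operatorname{Re}k\in V_\delta\cap V_{\delta'}$, formula (7.1) gives
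$$\dim\operatorname{Hom}(\delta_k,\delta'_k)=\dim\operatorname{Hom}(\delta,\delta').$$
So these specializations are simple and pairwise non-isomorphic.

*Surjectivity.* The lifting argument of Theorem 5.3 applies, with $\nu\circ\rho'$ extended $\mathbb Q$-linearly from $O'$ to $\mathbb E$. It shows that every discrete series has the character of some $\delta_k$ with $\operatorname{Re}k\in V_\delta$. This proves part 2.

*Continuous families.* A continuous family has locally constant $W_0$-character. Suppose it equals $\delta_{k_0}$ at $k_0$, with $\operatorname{Re}k_0\in V_\delta$. For nearby $k$ we still have $\operatorname{Re}k\in V_\delta$, so by (7.1) the family equals $\delta_k$. Thus $\delta$ is locally constant, which proves part 3. ∎

## 8. The three-parameter algebra of type $C_n^{(1)}$

Let $n\ge2$, $X=\mathbb Z^n$ and $R_0=\{\pm e_i,\pm e_i\pm e_j\}$. Put $Q=a_{e_1-e_2}$, $a=a_{e_n}$ and $b=b_{e_n}$. These take arbitrary values in $\mathbb C^\times$.

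For partitions with $|\lambda|+|\mu|=n$, let $r_{\lambda\mu}$ have coordinates $aQ^{j-i}$ for $(i,j)\in\lambda$ and $bQ^{j-i}$ for $(i,j)\in\mu$. By [OS, 6.2, 7.1, 8.7], the discrete series of $H_{|q|}$ correspond bijectively to the pairs for which $r_{\lambda\mu}(|q|)$ is residual. A combinatorial test for this is [OS, 6.4].

Writing $\lambda'$ for the conjugate partition, define
$$Z_{\lambda\mu}(y)=\prod_{(i,j)\in\lambda}\bigl(1-yQ^{\lambda_i+\mu'_j-i-j+1}\bigr)\prod_{(i,j)\in\mu}\bigl(1-yQ^{-(\mu_i+\lambda'_j-i-j+1)}\bigr).$$

**Corollary 8.1.** *For every complex $q$, the discrete series of $H_q$ correspond bijectively to the pairs $(\lambda,\mu)$ such that $r_{\lambda\mu}(|q|)$ is residual for $|q|$ and*
$$Z_{\lambda\mu}(a/b)\,Z_{\lambda\mu'}(ab)\prod_h(1+Q+\dots+Q^{h-1})\neq0\quad\text{at }q.$$
*Here $h$ runs over the hook lengths of $\lambda$ and of $\mu$.*

*Proof.* Put $\gamma_\lambda=\sum_{(i,j)\in\lambda}Q^{j-i}$, and let a bar denote $Q\mapsto Q^{-1}$. We use the identity
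$$\begin{aligned}T_{\lambda\mu}&:=(Q+Q^{-1}-2)\gamma_\lambda\bar\gamma_\mu+\gamma_\lambda+\bar\gamma_\mu\\&=\sum_{(i,j)\in\lambda}Q^{\lambda_i+\mu'_j-i-j+1}+\sum_{(i,j)\in\mu}Q^{-(\mu_i+\lambda'_j-i-j+1)},\end{aligned}$$
which is the case $t_2=t_1^{-1}=Q$ of [NY, Theorem 2.11 and its proof].

Encode a product $\prod(1-y)^{n_y}$ by the formal sum $\sum n_y\,y$, identifying $y$ with $y^{-1}$ and discarding $y=1$. This determines the product up to a unit. In $\operatorname{fd}_\delta^{-1}$, a long root contributes $(Q^{-1}-1)\alpha(r_{\lambda\mu})$. A short root contributes $(a^{-1}+b^{-1})\alpha(r_{\lambda\mu})-\alpha(r_{\lambda\mu})^2$.

The terms involving both $a$ and $b$ add up to $(a/b)T_{\lambda\mu}+ab\,T_{\lambda\mu'}$. The terms from $\lambda$ involving neither are $(Q^{-1}-1)(\gamma_\lambda\bar\gamma_\lambda-|\lambda|)+\gamma_\lambda$. By the identity for $T_{\lambda\lambda}$, these reduce to $\sum_h(Q^h-Q)$. The same holds for $\mu$. Together these terms give the displayed product.

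The remaining factors have the form $1-a^2Q^j$ or $1-b^2Q^j$, and each is coprime to all the other factors. If one of them vanishes at $q$, it also vanishes at $|q|$. But $\operatorname{fd}_\delta$ is regular and nonzero at $|q|$, so the net exponent of that factor is zero. Now apply Theorem B. ∎

**Example 8.2.** *A square-integrable simple module that is not a constituent of any $\delta_q$ with $|q|\in U_\delta$.*

Take $n=3$, $Q=4$, $a=z/4$ and $b=4z$, where $|z|=1$ and $z^4\ne1$. Put $t=(a,b^{-1},z)$. No root takes the value $\pm1$ at $t$, so $t$ has trivial stabilizer in $W_0$. The positive critical roots are $e_1$, $e_2$, $e_1-e_3$ and $e_2+e_3$. Hence
$$\mathcal P(t)=\{p:\ p_1\ge0,\ p_2\ge0,\ -p_2\le p_3\le p_1\}.$$

Let $L$ be a simple quotient of $H_q\otimes_{\mathcal A}t$. We use Rodier's argument for regular weights [Ro]. Let $\iota_w$ be the product of the $\iota_\alpha$ along a reduced word. For any weight $t'$ of $L$, the weight space $L_{wt'}$ equals $\iota_wL_{t'}$. So if $wt$ is a weight, then $\iota_{w^{-1}}\iota_w$ is nonzero on $L_t$. By (2.2), this forces $w^{-1}\mathcal C\subset\mathcal P(t)$. The form $\log|t|=-(p_1+p_2)\log4$ is negative on $\mathcal P(t)\setminus\{0\}$, so $L$ is square-integrable.

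Suppose $L$ is a constituent of $\delta_q$ with $|q|\in U_\delta$. Then $\delta$ has a weight $\tilde t$ reducing to $t$, and every root critical at $\tilde t$ is critical at $t$.

If all four roots above were critical at $\tilde t$, their values would be the generic $a$, $b^{-1}$, $Q^{-1}$ and $Q^{-1}$. The relation $e_1+e_2=(e_1-e_3)+(e_2+e_3)$ would then give $a/b=Q^{-2}$ in $\Lambda$, which is false. So $\mathcal P(\tilde t)$ contains one of the vectors $(0,0,\pm1)$, $\pm(1,-1,1)$. The form $p_1+p_2$ vanishes on each of them, contradicting Lemma 2.1.
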